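\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\En}{\mathcal E}
\newcommand{\ep}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1.} \emph{#2.}}

\title{Next Order Asymptotics for Riesz Interactions\\ in the Full Potential Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $n$ points in $\R^d$, or on a $d$-dimensional submanifold, with a Riesz or logarithmic interaction and an external potential. Petrache and Serfaty found the term of order $n^{1+s/d}$ in the minimal energy in $\R^d$ for $\max(0,d-2)\le s<d$ and regular equilibrium measures. We find it for all $-\min(2,d)<s<d$. For $s\le0$ nothing is assumed on the regularity of the equilibrium measure. For $s>0$ a density in $L^p$ with $p>d/(d-s)$ suffices, and the result is false for $p=d/(d-s)$. Under mild regularity the error term gains a power of $n$.

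On the sphere this proves the expansion conjectured by Brauchart, Hardin and Saff for $-2<s<d$. Combined with universal optimality, it gives the conjectured constant in dimensions $2$, $8$ and $24$.
\end{abstract}

\section{Introduction}

Let $M\subset\R^D$ be a $C^1$ submanifold of dimension $d\ge1$, closed as a subset and without boundary, with surface measure $dx$. The main examples are $\R^d$ and the sphere $\mathbb S^d$. This paper concerns the minimum over $M^n$, for large $n$, of
\begin{equation}\label{Hn}
H_n(x_1,\dots,x_n)=\sum_{i\ne j}g(x_i-x_j)+n\sum_{i=1}^nV(x_i),\qquad
g(x)=\begin{cases}|x|^{-s}&s>0,\\-\log|x|&s=0,\\-|x|^{-s}&s<0.\end{cases}
\end{equation}
Throughout we assume
\begin{equation}\label{range}
-\min(2,d)<s<d.
\end{equation}
For $s\ge d$ the kernel is not integrable. For $s\le-2$ it is not strictly conditionally positive definite. For $s\le-d$ the quantity $n^{1+s/d}$ no longer dominates bounded terms.

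The leading term of $\inf H_n$ is $n^2\En(\mu_V)$, where the equilibrium measure $\mu_V$ is the probability measure minimizing
$$\En(\mu)=I(\mu)+\int V\,d\mu,\qquad I(\mu)=\iint g(x-y)\,d\mu(x)\,d\mu(y).$$
Following work of Sandier--Serfaty \cite{SS} and Rougerie--Serfaty \cite{RS}, Petrache and Serfaty \cite{PS} identified the next term for $M=\R^d$ and $\max(0,d-2)\le s<d$. They require a H\"older density with a $C^1$ support and a prescribed behavior at its boundary. The restriction on $s$ comes from the Caffarelli--Silvestre extension, on which their screening construction rests. Error rates were later obtained in the Coulomb case \cite{AS,Se}, and local laws for $d-2<s<d$ \cite{PeS}.

Outside this range, the next term is known on flat tori, by Hardin, Saff, Simanek and Su \cite{HSSS} for $0\le s<d$ and by Lewin \cite{Lew} for $s>-1$. In $\R^d$, an upper bound for $0<s<d$ follows from the work of Cotar and Petrache \cite{CP1} on the uniform electron gas (see also \cite{LLS1}). It was known to match the minimum only for $s\ge d-2$ \cite{CP2,LLS2}.

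On $\mathbb S^d$ with $d\ge2$, the existence of the next term is a conjecture of Kuijlaars--Saff \cite{KS} and Brauchart--Hardin--Saff \cite[Conjecture 3]{BHS}. To our knowledge it was settled only for $(d,s)=(2,0)$, by B\'etermin and Sandier \cite{BS}, with the constant evaluated in \cite{OAI2}. Otherwise only its order of magnitude was known; see \cite{BGHM} for the history and for a recent extension to homogeneous submanifolds.

To state our results, write $\mu_V=\rho\,dx+\mu^\perp$ with $\mu^\perp$ singular, and let $\rho^*$ be the decreasing rearrangement of $\rho$. The constant $\xi=\xi_{d,s}$ is the minimum of a renormalized energy defined in Section \ref{sdef}. Put
\begin{gather*}
\Delta_n=n^{-1-s/d}\Big(\inf H_n-n^2\En(\mu_V)+\1_{s=0}\,\frac nd\log n\Big),\qquad
e(m)=\begin{cases}\xi\, m^{1+s/d}&s\ne0,\\ \xi m-\frac md\log m&s=0,\end{cases}\\
J=\int_Me(\rho)\,dx\ \text{ if $s<0$ or $\mu^\perp=0$},\qquad J=-\infty\ \text{ otherwise}.
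\end{gather*}
The admissibility required below holds for every continuous confining potential (Section \ref{sadm}).

\begin{theo}[Next order term]\label{th1}
Let $V$ be admissible.
\begin{enumerate}
\item If $s\le0$, then $\Delta_n\to J$.
\item If $s>0$, then $\limsup\Delta_n\le J$. Moreover $\Delta_n\to J$ if $J=-\infty$ or if
\begin{equation}\label{lorentz}
\int_0^1\rho^*(t)\,t^{-s/d}\,dt<\infty,
\end{equation}
in particular if $\rho\in L^p$ for some $p>\frac d{d-s}$.
\item For every $0<s<d$ there is a continuous admissible $V$ on $\R^d$ with $\mu^\perp=0$ and $\rho\in L^{d/(d-s)}$, so that $J$ is finite, for which $\liminf\Delta_n=-\infty$.
\end{enumerate}
\end{theo}

Thus the natural guess, that $\rho\in L^{1+s/d}$ should suffice when $s>0$, is wrong. Comparing Theorem \ref{th1} with \cite[Theorem 4]{PS} shows that $\xi$ is the constant of that paper whenever the latter is defined.

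\begin{theo}[Error term]\label{th2}
Let $V$ be admissible and let $M$ be of class $C^{1,\gamma}$, $0<\gamma\le1$. Assume that $\mu^\perp=0$, that $\rho$ is bounded, and that
\begin{equation}\label{besov}
\iint_{|x-y|\le t}|\rho(x)-\rho(y)|\,dx\,dy\le Ct^{d+\gamma}\qquad(0<t\le1).
\end{equation}
Then $\Delta_n=J+O(n^{-\kappa})$ for some $\kappa=\kappa(d,s,\gamma)>0$.
\end{theo}

Condition \eqref{besov} covers the densities of \cite{PS}. The theorem also applies with $V=0$ to every compact homogeneous submanifold as in \cite{BGHM}, since there the surface measure has constant potential.

\begin{theo}[The sphere and the value of the constant]\label{th3}
Let $d\ge2$ and $-2<s<d$, and let $\sigma$ be the uniform probability measure on $\mathbb S^d$. For some $\kappa>0$,
$$\min_{(\mathbb S^d)^n}\sum_{i\ne j}g(x_i-x_j)=
\begin{cases}I(\sigma)n^2+\xi\,|\mathbb S^d|^{-s/d}\,n^{1+s/d}+O(n^{1+s/d-\kappa})&s\ne0,\\[1mm]
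I(\sigma)n^2-\frac nd\log n+\big(\xi+\frac1d\log|\mathbb S^d|\big)n+O(n^{1-\kappa})&s=0.\end{cases}$$
For $d=2,8,24$, let $\Lambda$ be the triangular, $E_8$ or Leech lattice of covolume one, and let $\zeta_\Lambda$ be the analytic continuation of $\sum_{x\in\Lambda\setminus\{0\}}|x|^{-s}$. Then $\xi=\operatorname{sgn}(s)\,\zeta_\Lambda(s)$ for $s\ne0$, and $\xi=\zeta_\Lambda'(0)$ for $s=0$.
\end{theo}

The evaluation of $\xi$ uses the universal optimality of $\Lambda$, proved in \cite{CKMRV} for $d=8,24$ and in the recent preprint \cite{OAI} for $d=2$. Nothing else in the paper depends on these works. For the Thomson problem ($d=2$, $s=1$) the minimum is $n^2-1.1061\ldots\,n^{3/2}+O(n^{3/2-\kappa})$.

Some questions remain open. We do not find the best exponent $\kappa$, nor the value of $\xi$ in other dimensions, in particular for $d=4$. Condition \eqref{lorentz} is sharp in the scale of Lebesgue spaces, but we do not claim that it is necessary for each given measure.

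The main difficulty is to cut a finite piece out of an infinite configuration. Cutting a crystal along a cube of side $L$ may leave a surface charge with energy of order $L^{2d-2-s}$, which is not $o(L^d)$ when $s\le d-2$. Instead, we first subtract the low frequencies of the charge and then multiply by a smooth cutoff. Thinning the points slightly provides a diffuse reservoir from which the subtraction can be made. The resulting measure is rounded at random to a true configuration. Its mean can be prescribed exactly, so independent pieces do not interact on average. This last principle comes from the uniform electron gas \cite{LLS1,CP1}, and the reservoir is related to the fluid layer of \cite{LLS2}.

\subsection{The equilibrium measure and our assumptions}\label{sadm}

We call a Borel function $V:M\to(-\infty,+\infty]$ \emph{admissible} if there is a probability measure $\mu_V$ with compact support $\Sigma\subset M$, with $I(\mu_V)<\infty$ and $V\in L^1(\mu_V)$, such that
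\begin{equation}\label{EL}
\zeta:=g*\mu_V+\tfrac12V-I(\mu_V)-\tfrac12\int V\,d\mu_V\ge0\quad\text{on }M.
\end{equation}
Since $\int\zeta\,d\mu_V=0$, we have $\zeta=0$ $\mu_V$-a.e. This is Frostman's characterization of the equilibrium measure, in the form used in \cite{PS}.

A continuous $V:M\to\R$ is admissible if $M$ is compact or if $V/(1+g_-)\to+\infty$ at infinity. Indeed, the existence of a compactly supported minimizer of $\En$ is classical. Perturbing it by the normalized surface measure of $M\cap B(x,r)$ shows that the average of $\zeta$ over this set is nonnegative. The corresponding average of $|g(\cdot-y)|$ is at most $C(1+|g(x-y)|)$, so letting $r\to0$ gives \eqref{EL}.

\subsection{Definition of $\W$}\label{sdef}

As in \cite{HSSS,PS2}, we decompose the kernel into Gaussians $\phi_r(x)=e^{-|x|^2/r^2}$:
\begin{equation}\label{gauss}
g(x)=\int_0^\infty\big(\phi_r(x)-1+\beta(r)\big)\,d\lambda(r),\qquad d\lambda(r)=c_s\,r^{-1-s}\,dr.
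\end{equation}
Here $c_s=2/|\Gamma(s/2)|$ for $s\neq0$ and $c_0=1$, while $\beta(r)$ equals $1$, $1-e^{-1/r^2}$ or $0$ according as $s>0$, $s=0$ or $s<0$. In dimension $d$ we have $\phi_r=\psi_r*\psi_r$ with $\psi_r(x)=(\pi r^2/4)^{-d/4}e^{-2|x|^2/r^2}$, and likewise in dimension $D$.

Let $P$ be the law of a stationary point process $\nu$ on $\R^d$ with finite intensity $\theta$, multiple points being allowed. For a background density $m\ge0$ set
$$v_r(P,m)=\E\,|\psi_r*(\nu-m)(0)|^2,\qquad \W_R(P,m)=\int_0^R\big(v_r(P,m)-\theta\beta(r)\big)\,d\lambda(r).$$
The \emph{renormalized energy} is $\W(P,m)=\W_\infty(P,m)$ if $\theta=m$, and $+\infty$ otherwise. We define
$$\xi=\inf_P\W(P,1).$$
No electric field or extension enters this definition. Other energies expressed through two-point correlations appear in \cite{Leb}.

\subsection{Connection to the original problem}

Choose a Borel family of rotations $O_x$ of $\R^D$ taking $T_xM$ to $\R^d\times\{0\}$. Given $x_1,\dots,x_n\in M$, let $\nu_{n,x}=\sum_i\delta_{n^{1/d}O_x(x_i-x)}$ be the blow-up of the configuration at $x$. Let $\bar P_n$ be the image of $dx|_\Sigma$ under $x\mapsto(x,\nu_{n,x})$, where configurations carry the vague topology.

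\begin{theo}[Microscopic behavior]\label{th4}
Let $V$ be admissible with $J>-\infty$, and assume \eqref{lorentz} if $s>0$. If the configurations satisfy $H_n\le\inf H_n+o(n^{1+s/d})$, then $(\bar P_n)$ is tight. Each limit point has the form $dx|_\Sigma\otimes P_x$, where for a.e.\ $x$ the process $P_x$ is stationary and minimizes $\W(\cdot,\rho(x))$. In particular the infimum defining $\xi$ is attained.
\end{theo}

Section \ref{s2} contains the splitting formula and preliminary lemmas. The lower bound is proved in Section \ref{s3}. Section \ref{s4} contains the substitute for screening, which leads to the upper bound in Section \ref{s5} and to the error term in Section \ref{s6}. Section \ref{s7} treats lattices and the counterexample.

\section{Splitting formula and preliminaries on $\W$}\label{s2}

We write $\alpha=d-s$, $b=\min(\frac12,1+\frac sd)$ and $K_L=[-L/2,L/2)^d$, and we identify densities with measures. The positive constants $C,c,\kappa$ may change from line to line. A quantity is $O(L^{-\infty})$ if it is $O(L^{-j})$ for every $j$. We will often use that $\int_0^R r^d\,d\lambda=CR^\alpha$, and that $\int_R^\infty\beta\,d\lambda\le CR^{-\kappa}$ for $R\ge1$.

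\subsection{The splitting formula}

For a finite signed measure $f$ let
$$Q_r(f)=\iint\phi_r(x-y)\,df(x)\,df(y)=\int|\psi_r*f|^2\ge0.$$
By \eqref{gauss}, $I(f)\ge0$ if $f$ has zero mass, compact support and finite energy.

A \emph{fractional configuration} is a measure $\omega=\sum_iw_i\delta_{y_i}+\tau$. Here the $y_i$ are finitely many labelled points, $0\le w_i\le1$, and $\tau\ge0$ has compact support and $I(\tau)<\infty$. It is a \emph{configuration} if all $w_i=1$ and $\tau=0$. Let $I^*(\omega)$ be $I(\omega)$ with the terms $i=j$ omitted. If $\sigma\ge0$ has compact support, locally bounded potential and the same mass as $\omega$, then by \eqref{gauss}
\begin{equation}\label{F}
F(\omega,\sigma):=I^*(\omega)-2\int g*\sigma\,d\omega+I(\sigma)=\int_0^\infty\Big(Q_r(\omega-\sigma)-\beta(r)\sum_iw_i^2\Big)d\lambda(r).
\end{equation}

Let $\nu_n'$ and $\mu_n'$ be the images of $\sum_i\delta_{x_i}$ and $n\mu_V$ under $x\mapsto n^{1/d}x$. If $g*\mu_V$ is locally bounded, expressing $V$ through $\zeta$ and rescaling gives the splitting formula of \cite{SS,PS}:
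\begin{equation}\label{split}
n^{-1-s/d}\Big(H_n-n^2\En(\mu_V)+\1_{s=0}\frac nd\log n\Big)=2n^{-s/d}\sum_i\zeta(x_i)+\frac1nF(\nu_n',\mu_n').
\end{equation}

For a compactly supported $\sigma\ge0$ of integer mass $N$ and finite energy, define as in \cite{LLS1,CP1}
$$U(\sigma)=\inf\{\E\, I^*(\nu)-I(\sigma):\ \nu\text{ a random $N$-point configuration with }\E\nu=\sigma\}.$$
Superposing independent configurations gives the first inequality below. Averaging $H_n$ over configurations with mean $n\mu_V$ gives the second.
\begin{equation}\label{sub}
U(\sigma+\sigma')\le U(\sigma)+U(\sigma'),\qquad \Delta_n\le\frac1nU(\mu_n').
\end{equation}

\subsection{Small scales}

\begin{lem}\label{small}
If $\mu^\perp=0$, then for every $n$-point configuration $\nu$ in $\R^D$ and every $r>0$,
$$Q_r(\nu-\mu_n')\ge n-Cn\int_0^{r^d}\rho^*(t)\,dt.$$
\end{lem}
\begin{proof}
Write $\nu=\nu^1+\nu^2$, where $\nu^1$ is a maximal subfamily with mutual distances larger than $r/2$. Each point of $\nu^2$ is within $r/2$ of a point of $\nu^1$. Since $Q_r(\nu^2-\mu_n')\ge0$ and $2e^{-1/4}>1$,
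$$Q_r(\nu-\mu_n')\ge Q_r(\nu^1)+2\int\phi_r*\nu^1\,d\nu^2-2\int\phi_r*\nu^1\,d\mu_n'\ge n-2\int\phi_r*\nu^1\,d\mu_n'.$$
The function $x\mapsto\phi_r*\nu^1(n^{1/d}x)$ is at most $C$, by separation. Its integral over $\Sigma$ is at most $Cr^d$, because balls of radius $t$ meet $\Sigma$ in measure at most $Ct^d$. Hence its integral against $\rho$ is at most $C\int_0^{r^d}\rho^*$.
\end{proof}

\subsection{Elementary properties of $\W$}

Let $p_r(P)=\E\sum_{y_i\in K_1}\sum_{j\ne i}\phi_r(y_i-y_j)$, which increases with $r$. Expanding the square and using Jensen's inequality, we find
\begin{equation}\label{vr}
v_r(P,m)=p_r(P)+\theta+\pi^{d/2}r^dm(m-2\theta),\qquad v_r(P,m)\ge\pi^{d/2}r^d(\theta-m)^2.
\end{equation}
The first relation, used for $r\le1$, shows that $\W_R$ is well defined. It also gives $\W_R\ge\int_1^Rv_r\,d\lambda-C\theta$ for $R\ge2$ and $m\le A$, with $C$ depending on $A$. Together with the second relation, this yields
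\begin{equation}\label{apriori}
\W_R\ge-C\min(1,\theta),\qquad
\W_R\le C_0\ \Longrightarrow\ \theta+\int_1^Rv_r\,d\lambda+R^\alpha(\theta-m)^2\le C.
\end{equation}
In particular $\xi>-\infty$. Also $\xi<+\infty$, by Poisson summation for a randomly translated lattice.

For $m>0$, let $P'$ be the image of $P$ under $x\mapsto m^{1/d}x$ and let $R'=m^{1/d}R$. Then $v_r(P,m)=m\,v_{m^{1/d}r}(P',1)$, so
\begin{equation}\label{scal}
\W_R(P,m)=m^{1+s/d}\,\W_{R'}(P',1)+\1_{s=0}\,\theta\int_0^R\big(\beta(m^{1/d}r)-\beta(r)\big)\frac{dr}r.
\end{equation}
For $R=\infty$ the last integral equals $-\frac1d\log m$. Hence $\inf_P\W(P,m)=e(m)$, which also holds for $m=0$. The function $e$ is H\"older continuous with exponent $b$ on bounded intervals.

\subsection{Rounding}

The next lemma is a dyadic version of the pivotal sampling of Deville and Till\'e \cite{DT}. For a compact set $Z\subset\R^D$, let $N_Z(t)$ count the dyadic cubes meeting $Z$ in the coarsest generation of diameter at most $t$. Put $t_Z(u)=\min\big(\operatorname{diam}Z,\ \inf\{t:N_Z(t)\le u\}\big)$.

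\begin{lem}\label{round}
Let $\omega=\sum w_i\delta_{y_i}+\tau$ be a fractional configuration in $Z$ with integer mass $N$, and let $z=\sum w_i(1-w_i)+\tau(Z)$. There is a random $N$-point configuration $\nu$ with $\E\nu=\omega$ such that, up to an arbitrarily small error,
$$\E\,I^*(\nu)\le I^*(\omega)-\int_0^zg(t_Z(u))\,du.$$
\end{lem}
\begin{proof}
We may assume $I^*(\omega)<\infty$. Replace $\tau$ by $j$ independent points with law $\tau/\tau(Z)$ and weight $\tau(Z)/j$. This preserves the mean, and changes $\E I^*$ and $z$ by $O(1/j)$. So we may assume $\tau=0$.

A \emph{move} takes two weights $w_i,w_j\in(0,1)$ and replaces them by $w_i+\eta$ and $w_j-\eta$. Here $\eta$ is centered and takes two values, each of which brings one of the weights to $0$ or $1$. In conditional expectation, a move preserves the measure, lowers $\sum w_i(1-w_i)$ by $2\E\eta^2$, and changes $I^*$ by $-2g(y_i-y_j)\E\eta^2$.

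Go through the dyadic generations from fine to coarse, making moves inside each cube until it holds at most one fractional weight. Finish with arbitrary moves. Since the mass is an integer, we end with a configuration $\nu$.

Let $\pi$ be the expectation of $\sum2\eta^2\delta_{|y_i-y_j|}$, summed over all moves. It has mass $z$, and $\E I^*(\nu)=I^*(\omega)-\int g\,d\pi$. Once the generation defining $N_Z(t)$ has been treated, $\sum w_i(1-w_i)\le N_Z(t)$, and all earlier moves had length at most $t$. Thus $\pi((t,\infty))\le N_Z(t)$. Also $\pi$ is carried by $[0,\operatorname{diam}Z]$. As $-g$ is increasing, the claim follows.
\end{proof}

If $Z=\overline{K_L}$, or if $Z=L\Sigma$, then $t_Z(u)\le CLu^{-1/d}$. Since $s>-d$, the cost of rounding then satisfies
\begin{equation}\label{cost}
-\int_0^zg(t_Z(u))\,du\le CL^d(z/L^d)^b\qquad(0\le z\le L^d).
\end{equation}
In particular, the right side bounds $U(\tau)$ for any $\tau$ on $Z$ of finite energy and integer mass $z$. Taking $\tau=\1_{K_1}$ in the lemma gives $U(\1_{K_1})<0$ for $s>0$.

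\section{Lower bound}\label{s3}

In this section we assume that $J>-\infty$, and that \eqref{lorentz} holds if $s>0$. For $s\ge0$ this means that $\mu^\perp=0$ and
\begin{equation}\label{dom}
\int_0^1\Big(\int_0^{r^d}\rho^*(t)\,dt\Big)d\lambda(r)<\infty.
\end{equation}
For $s=0$ we used that $\rho\log\rho\in L^1$ is equivalent to $\int_0^1\rho^*(t)\log\frac1t\,dt<\infty$. In all cases $g*\mu_V$ is locally bounded, so \eqref{split} applies. The use of tagged blow-ups below follows \cite{SS,PS}.

\begin{pro}\label{lower}
For any sequence of configurations on $M$, the sequence $(\bar P_n)$ is tight. Each limit point has the form $dx|_\Sigma\otimes P_x$, with $P_x$ stationary on $\R^d$. Along the corresponding subsequence,
$$\liminf\frac1nF(\nu_n',\mu_n')\ge\int_\Sigma\W(P_x,\rho(x))\,dx\ge J.$$
\end{pro}
\begin{proof}
\step1{Compactness and stationarity}
By Fubini's theorem,
\begin{equation}\label{count}
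\int_\Sigma\nu_{n,x}(B_R)\,dx\le CR^d\qquad\text{for all }R>0.
\end{equation}
This gives tightness, and finite intensity for a.e.\ $P_x$. As $M$ is $C^1$, the limit configurations lie in $\R^d\times\{0\}$. The first marginal of $\bar P_n$ does not depend on $n$. By Lusin's theorem, we may therefore treat measurable functions of $x$ as continuous when passing to the limit.

In a chart $\Phi$, fix $a\in\mathbb Q^d$ and set $\tilde x=\Phi(\Phi^{-1}(x)+n^{-1/d}a)$. The map $x\mapsto\tilde x$ preserves $dx|_\Sigma$ up to $o(1)$ in total variation, and $O_{\tilde x}\to O_x$ in measure. So $\nu_{n,\tilde x}$ is asymptotically the translate of $\nu_{n,x}$ by $-O_xD\Phi\,a$. Hence a.e.\ $P_x$ is invariant under a dense set of translations, and thus under all of them.

\step2{A single scale}
Put $A_n(r)=\frac1nQ_r(\nu_n'-\mu_n')$. We claim that for every $r>0$,
\begin{equation}\label{onescale}
\liminf A_n(r)\ge\int_\Sigma v_r(P_x,\rho(x))\,dx.
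\end{equation}
Let $\chi_R$ be the indicator function of $B_R^d\times B_R^{D-d}$ divided by $|B_R^d|$. Since $M$ is $C^1$, we have $n\int_\Sigma\chi_R(O_x(z-n^{1/d}x))\,dx\le1+o(1)$ uniformly in $z\in\R^D$. Denoting by $\mu_{n,x}$ the blow-up of $n\mu_V$ at $x$, we deduce
$$(1+o(1))A_n(r)\ge\int_\Sigma\int_{\R^D}\chi_R(z)\,|\psi_r*(\nu_{n,x}-\mu_{n,x})(z)|^2\,dz\,dx.$$
For a.e.\ $x$, the differentiation theorem gives $\mu_{n,x}\to\rho(x)\mathcal H^d|_{\R^d}$ and $\mu_{n,x}(B_t)\le C_xt^d$ for all $t$. So $\psi_r*\mu_{n,x}$ converges locally uniformly. By \eqref{count}, the contribution of far away points to $\psi_r*\nu_{n,x}$ is small in $L^1(\Sigma)$, uniformly in $n$ and in $z\in\operatorname{supp}\chi_R$. The inner integral therefore converges in law, and Fatou's lemma applies.

The Gaussian $\psi_r$ is the product of its analogues on $\R^d$ and $\R^{D-d}$, and the second factor has $L^2$ norm one. By stationarity, the limit has conditional expectation $v_r(P_x,\rho(x))\int_{B_R^{D-d}}\psi_r^2$ given $x$. Letting $R\to\infty$ proves \eqref{onescale}.

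\step3{Integration over scales}
By \eqref{F}, $\frac1nF(\nu_n',\mu_n')=\int(A_n-\beta)\,d\lambda$, and we may assume that its lower limit is not $+\infty$. The integrands have a common integrable minorant. For $s<0$ it is $0$. For $s\ge0$ it is $-\beta$ on $r\ge1$, and it comes from Lemma \ref{small} and \eqref{dom} on $r\le1$.

Fatou's lemma and \eqref{onescale} first show that $\int_1^\infty v_r(P_x,\rho(x))\,d\lambda<\infty$ for a.e.\ $x$. By \eqref{vr}, $P_x$ then has intensity $\rho(x)$. Since $\beta=\beta\int\rho$ in all cases, they also give
$$\liminf\frac1nF(\nu_n',\mu_n')\ge\int_0^\infty\int_\Sigma\big(v_r(P_x,\rho)-\rho\beta(r)\big)\,dx\,d\lambda(r).$$
By \eqref{vr} the integrand is at least $-\min(\rho\beta,\pi^{d/2}r^d\rho^2)$. This is integrable, because $\rho^{1+s/d}\in L^1$ if $s>0$ and $\rho\log\rho\in L^1$ if $s=0$. We conclude by Fubini's theorem and \eqref{scal}.
\end{proof}

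\section{Screening by filtering}\label{s4}

In this section constants depend only on $d$ and $s$, unless otherwise stated.

\begin{pro}\label{key}
For every $L\ge2$ with $L^d\in\mathbb N$, and every stationary $P$ of finite intensity,
$$L^{-d}U(\1_{K_L})\le\W_L(P,1)+CL^{-\kappa}.$$
\end{pro}
\begin{proof}
By \eqref{cost} the left side is at most $C$. So by \eqref{apriori} we may assume that $L$ is large, that $|\W_L(P,1)|\le C$, and that the bounds in \eqref{apriori} hold. Write $K=K_L$, $v_r=v_r(P,1)$ and $f=\nu-1$.

Since $p_r$ increases, \eqref{vr} gives $v_r\le C$ for $r\le1$. In particular $\E\nu(K)^2\le CL^{2d}$. Let $S$ be the spectral measure of $f$, so that $\E|\int\varphi\,df|^2=\int|\hat\varphi|^2\,dS$ for Schwartz functions $\varphi$. Then
$$v_r=\int\hat\phi_r\,dS,\qquad\hat\phi_r(k)=\pi^{d/2}r^de^{-r^2|k|^2/4},$$
and therefore $S(B_t)\le Ct^d$ for $t\ge1$.

Set
$$\ep=L^{-\alpha/(3d+3\alpha+5)},\qquad \ell=\ep^3L.$$
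Take $\chi\in C_c^\infty(K)$ with $0\le\chi\le1$, $\chi=1$ on $K_{(1-\ep)L}$ and $|\nabla^j\chi|\le C_j(\ep L)^{-j}$. Take a radial Schwartz function $\Psi$ with $\1_{B_{1/\ell}}\le\hat\Psi\le\1_{B_{2/\ell}}$. Define
$$u=\Psi*f,\qquad h=f-u,\qquad Z=\int\chi\,dh,\qquad\tilde f=\chi h-ZL^{-d}\1_K.$$
The measure $\tilde f$ is supported in $K$ and has zero mass.

\step1{The low frequencies are small}
From $\int_\ell^{2\ell}v_r\,d\lambda\le C$ we get $S(B_{2/\ell})\le C\ell^{-\alpha}$. Hence $\E|\nabla^ju(x)|^2\le C_j\ell^{-\alpha-2j}$. Applying the Sobolev inequality on $C\ep^{-3d}$ cubes of side $\ell$ covering $K$, we obtain
$$\E\sup_K|u|^2\le C\ep^{-3d}\ell^{-\alpha}=C\ep^5.$$
By \eqref{apriori} we also have $(\theta-1)^2\le C\ep^5$.

The spectral measure $S_h=(1-\hat\Psi)^2S$ of $h$ is at most $S$, and it is carried by $\{|k|\ge1/\ell\}$. We have
\begin{equation}\label{chihat}
\E|\widehat{\chi h}(q)|^2=\int|\hat\chi(q-k)|^2\,dS_h(k),\qquad |\hat\chi(q)|+\frac{|\nabla\hat\chi(q)|}L\le\frac{C_jL^d}{(1+\ep L|q|)^j}.
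\end{equation}
If $|q-k|\ge\ep|k|$, then $\ep L|q-k|\ge\ep^{-1}\ell|k|$. Moreover $\int(\ell|k|)^{-j}dS_h\le C$ for $j>d$. So such pairs $(q,k)$ contribute $O(L^{-\infty})$, both for fixed $q$ and after integration in $q$. In particular,
\begin{equation}\label{low}
\E|\widehat{\chi h}(q)|^2+\E|\nabla\widehat{\chi h}(q)|^2=O(L^{-\infty})\quad\text{uniformly for }|q|\le\frac1{2\ell},\qquad \E Z^2=O(L^{-\infty}).
\end{equation}
Consequently the event $G=\{\sup_K|u|\le\ep/4,\ |Z|\le\ep L^d/4\}$ satisfies
\begin{equation}\label{G}
\mathbb P(G^c)\le\ep^2,\qquad\E[\1_{G^c}\nu(K)]\le C\ep L^d.
\end{equation}

\step2{The energy of $\tilde f$ at scales $r\ge1$}
We use $Q_r(\tilde f)=(2\pi)^{-d}\int\hat\phi_r|\hat{\tilde f}|^2$. Note that $\E\big[|\chi h|(K)^2\big]\le CL^{2d}$.

Let first $1\le r\le L$. If $|q-k|\le\ep|k|$, then $\hat\phi_r(q)\le(1-\ep)^{-d}\hat\phi_{(1-\ep)r}(k)$. The other pairs, and the term containing $Z$, are negligible by Step 1. Since $(2\pi)^{-d}\int|\hat\chi|^2\le L^d$, \eqref{chihat} gives
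$$\E Q_r(\tilde f)\le(1-\ep)^{-d}L^dv_{(1-\ep)r}+O(L^{-\infty}).$$

Let now $r\ge L$. Since $\hat{\tilde f}(0)=0$, \eqref{low} gives $\E|\hat{\tilde f}(q)|^2\le|q|^2O(L^{-\infty})$ for $|q|\le1/(2\ell)$. For other $q$ we use the bound $CL^{2d}$. Hence
$$\E Q_r(\tilde f)\le r^{-2}O(L^{-\infty})+CL^{2d}e^{-cr^2/\ell^2}.$$
As $s>-2$ and $L/\ell=\ep^{-3}$, the integral of this bound over $r\ge L$ is $O(L^{-\infty})$. Using \eqref{apriori}, and $v_r\le C$ for $r\le1$, we conclude that
\begin{equation}\label{IR}
\int_1^\infty\E Q_r(\tilde f)\,d\lambda\le L^d\Big(\int_1^Lv_r\,d\lambda+C\ep\Big).
\end{equation}

\step3{The energy at scales $r\le1$}
Let $y_i$ be the points of $\nu$. Put $Y=\sum_i\chi(y_i)^2$ and $X_r=Q_r(\chi f)-\beta(r)Y$. For $r\le1$ we have $\iint\chi(x)\chi(y)\phi_r(x-y)=\pi^{d/2}r^dL^d(1+O(\ep))$. So by \eqref{vr},
$$\E X_r\le L^d\big(p_r+\theta(1-\beta)\big)+(1-2\theta)\iint\chi(x)\chi(y)\phi_r(x-y)\le L^d\big(v_r-\theta\beta+C\ep r^d\big).$$
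Also $X_r\ge-Cr^d\nu(K)$. On $G$, the difference $\tilde f-\chi f$ is a function bounded by $\ep/2$, so $Q_r(\tilde f)\le Q_r(\chi f)+C\ep r^d(\nu(K)+L^d)$. With \eqref{G}, it follows that
$$\E\big[\1_G(Q_r(\tilde f)-\beta Y)\big]\le L^d\big(v_r-\theta\beta+C\ep r^d\big)\qquad(r\le1).$$
For $r\ge1$ we use \eqref{IR}, $Q_r\ge0$ and $\E[\1_GY]\ge(\theta-C\ep)L^d$. Altogether,
\begin{equation}\label{total}
\E\Big[\1_G\int_0^\infty\big(Q_r(\tilde f)-\beta Y\big)\,d\lambda\Big]\le L^d\big(\W_L(P,1)+C\ep\big).
\end{equation}

\step4{Construction of the configuration}
Let $N=\lfloor(1-\ep)L^d\rfloor$ and $m=N/L^d$, and set
$$\omega=m\1_K+(1-2\ep)\1_G\,\tilde f.$$
This measure has mass $N$. On $G$ it consists of the points $y_i$ with weights $(1-2\ep)\chi(y_i)$, together with a density on $K$ that is within $\ep/2$ of $m-(1-2\ep)\chi$. This density is nonnegative, so $\omega$ is a fractional configuration. Its mean $\sigma=\E\omega$ satisfies
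$$\sigma\le\big(m+|\theta-1|+\mathbb P(G^c)+\ep/2\big)\1_K\le\1_K.$$
By \eqref{F} and \eqref{total}, $\E F(\omega,m\1_K)\le L^d(\W_L(P,1)+C\ep)$.

The quantity $z$ of Lemma \ref{round} satisfies $z\le N$ and $\E z\le C\ep L^d$. Apply that lemma conditionally on $\omega$. By \eqref{cost} and Jensen's inequality, we obtain a random $N$-point configuration $\nu'$ with mean $\sigma$ such that
$$\E F(\nu',m\1_K)\le L^d\big(\W_L(P,1)+C\ep^b\big).$$
The left side equals $\E I^*(\nu')-I(\sigma)+I(\sigma-m\1_K)$, which is at least $U(\sigma)$. Finally, \eqref{sub} and \eqref{cost} give
$$U(\1_K)\le U(\sigma)+U(\1_K-\sigma)\le U(\sigma)+C\ep^bL^d.\qedhere$$
\end{proof}

The first part of the next corollary says that jellium and the uniform electron gas have the same energy throughout \eqref{range}.

\begin{cor}\label{ueg}
\begin{enumerate}
\item If $L^d\in\mathbb N$, then $\xi\le L^{-d}U(\1_{K_L})\le\xi+CL^{-\kappa}$. In particular $\xi<0$ for $s>0$.
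\item If $0\le m\le A$ and $R\ge2$, then $\W_R(P,m)\ge e(m)-C_AR^{-\kappa}$ for every stationary $P$ of finite intensity.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\nu$ be a random $L^d$-point configuration with mean $\1_{K_L}$. Put independent copies of $\nu$ in the cubes $K_L+Lj$, $j\in\mathbb Z^d$, and apply a uniform random translation. Call the resulting process $P_\nu$. Independent centered terms are orthogonal, so $v_r(P_\nu,1)=L^{-d}\E Q_r(\nu-\1_{K_L})$. Hence
\begin{equation}\label{tile}
\W(P_\nu,1)=L^{-d}\,\E F(\nu,\1_{K_L}).
\end{equation}
This proves the first inequality in item 1. The second follows from Proposition \ref{key}, since $\W_L(P,1)\le\W(P,1)+CL^{-\kappa}$.

For item 2 we may assume that $R$ is large and $\W_R(P,m)\le e(m)$. Then $\theta\le C$ and $|\theta-m|\le CR^{-\alpha/2}$ by \eqref{apriori}. If $m\le R^{-d/2}$, the bounds $\W_R\ge-C\theta$ and $|e(m)|\le Cm^b$ suffice.

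Otherwise $R'\ge R^{1/2}$ in \eqref{scal}. Let $L^d=\lfloor R'^d\rfloor$. By item 1 and Proposition \ref{key},
$$\W_{R'}(P',1)\ge\xi-CL^{-\kappa}-\frac\theta m\int_L^\infty\beta\,d\lambda,$$
where the last term vanishes for $s<0$. For $s=0$, the last term in \eqref{scal} is $-\frac\theta d\log m+O(R^{-1})=-\frac md\log m+O(R^{-\kappa})$. Inserting these bounds into \eqref{scal} proves the claim.
\end{proof}

\section{The upper bound on the energy}\label{s5}

\subsection{Cells}

Fix a compact neighborhood $\tilde\Sigma$ of $\Sigma$ in $M$. Given $L\ge4$, put $t=Ln^{-1/d}$. We always take $t$ small.

\begin{lem}\label{cells}
There is $\delta=\delta(t)$, tending to $0$ with $t$ and at most $Ct^{\gamma/2}$ if $M$ is $C^{1,\gamma}$, with the following property. Let $\varpi$ be a measure of mass at most $Cn$ on $n^{1/d}\tilde\Sigma$. There are at most $CnL^{-d}$ disjoint cells $C_j=\Phi_j(K_L)\subset n^{1/d}M$, with $\Phi_j$ of class $C^1$, such that:
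\begin{itemize}
\item $|x-y|\le|\Phi_j(x)-\Phi_j(y)|\le(1+\delta)|x-y|$;
\item each core $C_j^\circ=\Phi_j(K_{L-\sqrt L})$ is at distance at least $\sqrt L/2$ from $n^{1/d}M\setminus C_j$;
\item the $\varpi$-mass outside the cores is at most $Cn(L^{-1/2}+\sqrt t)$.
\end{itemize}
\end{lem}
\begin{proof}
We work before dilation. Take a randomly translated grid of cubes of side $\sqrt t$ in $\R^D$. Near each cube $B$ that meets $\tilde\Sigma$, the manifold is a graph of slope at most $\delta$ over a tangent plane. Take a randomly translated grid of side $t$ in that plane and lift its cubes to $M$. Keep the lifts that meet $\tilde\Sigma$ and lie in $B$ at distance at least $t$ from $\partial B$.

The first two properties are clear. The cells are disjoint subsets of a fixed compact set, each of measure at least $t^d$, which bounds their number. A given point of $\tilde\Sigma$ lies outside the cores with probability at most $C(\sqrt t+L^{-1/2})$. So some choice of grids has the third property.
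\end{proof}

Let now $\rho\le A$ be any density supported in $\Sigma$, and let $\rho_n'=\rho(n^{-1/d}\cdot)$. Constants may depend on $A$. Set
$$\vartheta=\sqrt t+\delta+t^{-d}\iint_{|x-y|\le2\sqrt d\,t}|\rho(x)-\rho(y)|\,dx\,dy,\qquad \mathcal R=L^{-c}+L^C\vartheta^c.$$
Approximating $\rho$ in $L^1$ by continuous functions shows that $\vartheta\to0$ as $t\to0$. Under the assumptions of Theorem \ref{th2}, $\vartheta\le Ct^{\gamma/2}$. The exponents in $\mathcal R$ depend only on $d$ and $s$.

We always take $\varpi$ at least as large as the surface measure on $n^{1/d}\tilde\Sigma$. Let $\sigma_j\le2A$ be the density on $K_L$ whose image under $\Phi_j$ is the measure $\rho_n'|_{C_j}$. Let $m_j$ be its average, and let $\eta_j=\int_{K_L}|\sigma_j-m_j|$. The Jacobians are $1+O(\delta)$, and $e$ is H\"older continuous. Hence, by Jensen's inequality,
\begin{equation}\label{riemann}
\sum_j\eta_j\le Cn\vartheta,\qquad\sum_jL^de(m_j)=n\int_Me(\rho)\,dx+O(n\mathcal R).
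\end{equation}

\begin{lem}\label{onecell}
Let $N_j=\lfloor m_jL^d\rfloor\ge1$, and let $\sigma_j'$ be the multiple of $\sigma_j$ with mass $N_j$. Then
$$U\big((\Phi_j)_\#\sigma_j'\big)\le L^de(m_j)+CL^{d-c}+CL^C(\eta_j^c+\delta).$$
\end{lem}
\begin{proof}
Write $N=N_j$, $m=N/L^d$, $\sigma=m\1_{K_L}$ and $\sigma'=\sigma_j'$, so that $\|\sigma-\sigma'\|_{L^1}\le\eta_j$. We use Corollary \ref{ueg} with $\kappa\le d+s$. By scaling,
$$U(\sigma)\le L^de(m)+CL^dm^{1+s/d}N^{-\kappa/d}\le L^de(m_j)+CL^{d-c}.$$

Let $\bar g=g+CL^2$, with $C$ such that $\bar g\ge1+|g|$ on $K_L-K_L$. Replacing $g$ by $\bar g$ shifts $U(\sigma)$ and $U(\sigma')$ by the same amount. Since $\bar g$ is locally in $L^q$ for some $q>1$, H\"older's inequality gives
\begin{equation}\label{holder}
\|\bar g*\tau\|_{L^\infty(K_L)}\le CL^C\|\tau\|_{L^1}^c\qquad\text{for densities }0\le\tau\le 2A\,\1_{K_L}.
\end{equation}
In particular, the $\bar g$-energies of $\sigma$ and $\sigma'$ differ by at most $CL^C\eta_j^c$.

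Take a law on $K_L^N$ that almost attains $U(\sigma)$, and multiply it by $\prod_i\min(1,\sigma'(y_i)/m)$. This lowers its $\bar g$-energy. The new measure has mass $1-p$ with $p\le\eta_j$, and its intensity is $\sigma'-\tau$ for a density $\tau\ge0$ of mass $pN$. If $p>0$, add to it $p\,(\tau/pN)^{\otimes N}$. We obtain a probability law with intensity $\sigma'$. By \eqref{holder}, the added energy is at most $N\|\bar g*\tau\|_\infty\le CL^C\eta_j^c$.

Finally we push this law forward by $\Phi_j$. We have $|g(\Phi_j x-\Phi_j y)-g(x-y)|\le C\delta\bar g(x-y)$, and all the $\bar g$-energies involved are at most $CL^C$. So this step costs at most $CL^C\delta$.
\end{proof}

\subsection{Proof of Theorems \ref{th1} (items 1 and 2) and \ref{th4}}

\step1{The bounded part}
Apply the preceding construction to $\rho_A=\min(\rho,A)$. Let $\sigma=\sum_j(\Phi_j)_\#\sigma_j'$, omitting the cells with $N_j=0$. Then $\sigma\le\mu_n'$ has integer mass, at least $n\int\rho_A-Cn\mathcal R$. By \eqref{sub}, \eqref{riemann}, Lemma \ref{onecell} and Jensen's inequality,
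\begin{equation}\label{upb}
U(\sigma)\le n\int_M e(\rho_A)\,dx+Cn\mathcal R.
\end{equation}

\step2{The singular part}
Let $Z\subset\Sigma$ be compact with zero surface measure, and let $z=\mu_V(Z)$. Let $\tau$ be the multiple of $\mu_n'|_{n^{1/d}Z}$ with mass $\lfloor nz\rfloor$. The $t$-neighborhood of $Z$ in $M$ has measure $o(1)$, so $N_Z(t)=o(t^{-d})$ as $t\to0$. Hence, for each $\ep>0$, there is $u_0$ independent of $n$ such that $t_{n^{1/d}Z}(u)\le\ep(n/u)^{1/d}$ for $u\ge u_0$.

In Lemma \ref{round}, the range $u\le u_0$ contributes at most $C(\log n+n^{-s/d})=o(n)$. Thus
$$\limsup\frac1nU(\tau)\le-\int_0^zg(\ep u^{-1/d})\,du.$$
As $\ep\to0$, the right side tends to $0$ if $s<0$, and to $-\infty$ if $s\ge0$ and $z>0$.

\step3{Conclusion}
The remainder $\mu_n'-\sigma-\tau$ is nonnegative and has integer mass. By \eqref{cost}, its contribution to $U(\mu_n')$ is at most
$$Cn\Big(C_A\mathcal R+\int(\rho-A)_+\,dx+\mu^\perp(M\setminus Z)+\frac1n\Big)^b,$$
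where the first constant does not depend on $A$. Let $n\to\infty$, then $L\to\infty$, then $A\to\infty$, and let $\mu^\perp(M\setminus Z)\to0$. We have $\int e(\rho_A)\to\int e(\rho)$, since $e$ is monotone for large arguments. By \eqref{sub},
$$\limsup\Delta_n\le\limsup\frac1nU(\mu_n')\le J.$$

This settles the case $J=-\infty$. In the remaining cases of items 1 and 2, the matching lower bound follows from \eqref{split}, \eqref{EL} and Proposition \ref{lower}. For almost minimizers, that proposition gives $\int_\Sigma\W(P_x,\rho)\,dx\le\int_\Sigma e(\rho)\,dx$. Since $\W(P_x,\rho)\ge e(\rho)$, equality holds a.e., which proves Theorem \ref{th4}.\qed

\section{The error term}\label{s6}

We now prove Theorem \ref{th2}. Take $L=n^a$, with $a>0$ so small that $\mathcal R\le Cn^{-\kappa}$ and $\delta\le L^{-1}$. Then \eqref{upb} and Step 3 above give $\Delta_n\le J+Cn^{-\kappa}$.

For the lower bound, write $\sigma=\mu_n'$ and let $\nu$ be an $n$-point configuration on $n^{1/d}M$. We may assume $F(\nu,\sigma)\le Cn$. Apply Lemma \ref{cells}, with $\varpi$ the restriction to $n^{1/d}\tilde\Sigma$ of the sum of $\nu$ and the surface measure.

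\step1{Counting points}
By Lemma \ref{small} and \eqref{F}, $\int_1^\infty Q_r(\nu-\sigma)\,d\lambda\le Cn$. So for some $r\in[L,2L]$ we have $Q_r(\nu)\le2Q_r(\nu-\sigma)+2Q_r(\sigma)\le CnL^d$. Hence
\begin{equation}\label{second}
\sum_j\nu(C_j)^2\le CnL^d.
\end{equation}

\step2{Discarding large scales}
Let $R=L^{1/(4+4\alpha)}$, and set
$$g_R=\int_0^R\phi_r\,d\lambda,\qquad a_R=\int_{\R^d}g_R=CR^\alpha,\qquad b_R=\int_0^R(1-\beta)\,d\lambda\ge0,\qquad h=g_R*\sigma.$$
Since $Q_r\ge0$, formula \eqref{F} gives
\begin{equation}\label{trunc}
F(\nu,\sigma)\ge\sum_{i\ne i'}g_R(y_i-y_{i'})-2\int h\,d\nu+\int h\,d\sigma+nb_R-CnR^{-\kappa},
\end{equation}
where the $y_i$ are the points of $\nu$.

We have $0\le h\le CR^\alpha$ everywhere, and $h=O(n^{-\infty})$ on $n^{1/d}(M\setminus\tilde\Sigma)$. We claim that
$$|h-m_ja_R|\le CL^C(\eta_j^c+\delta)+O(n^{-\infty})\qquad\text{on }C_j^\circ.$$
Indeed, distances larger than $\sqrt L/2$ contribute $O(n^{-\infty})$. The map $\Phi_j$ changes $g_R$ by at most $C\delta g_{2R}$. The difference $\sigma_j-m_j$ is handled by H\"older's inequality, as in \eqref{holder}.

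Put $\theta_j=L^{-d}\nu(C_j^\circ)$. We sum the errors using the Cauchy--Schwarz inequality, \eqref{second} and \eqref{riemann}. The points outside the cores cost at most $CnR^\alpha(L^{-1/2}+\sqrt t)$, and $|\sigma(C_j^\circ)-m_jL^d|\le CL^{d-1/2}$. Therefore
\begin{equation}\label{back}
-2\int h\,d\nu+\int h\,d\sigma\ge\sum_jL^da_Rm_j(m_j-2\theta_j)-Cn\mathcal R.
\end{equation}

\step3{Periodizing each cell}
Pull the points of $\nu$ in $C_j^\circ$ back to $K_L$ and dilate them by $1+\delta$. Their mutual distances are now at least the original ones, and they lie in $K_{L-\sqrt L/2}$. Repeat them with period $L$ and translate at random. This gives a stationary process $P_j$ of intensity $\theta_j$, in which different periods interact through $g_R$ only by $O(n^{-\infty})$. By \eqref{vr},
$$L^d\,\W_R(P_j,m_j)\le\sum_{\substack{i\ne i'\\ y_i,y_{i'}\in C_j^\circ}}g_R(y_i-y_{i'})+L^d\big(a_Rm_j(m_j-2\theta_j)+\theta_jb_R\big)+O(n^{-\infty}).$$
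Since $g_R\ge0$ and $b_R\ge0$, we deduce from \eqref{trunc}, \eqref{back}, Corollary \ref{ueg} and \eqref{riemann} that
$$F(\nu,\sigma)\ge\sum_jL^d\,\W_R(P_j,m_j)-Cn\mathcal R\ge nJ-Cn\mathcal R.$$
Together with \eqref{split}, this completes the proof.\qed

\section{Lattices and a counterexample}\label{s7}

\subsection{Proof of Theorem \ref{th3}}

The expansion is Theorem \ref{th2} with $M=\mathbb S^d$, $V=0$ and $\rho=1/|\mathbb S^d|$.

To evaluate $\xi$ we compare energies one Gaussian at a time, as Petrache and Serfaty did in \cite{PS2}. We need the following case of universal optimality, from \cite{CKMRV} for $d=8,24$ and from \cite{OAI} for $d=2$:

\smallskip
\emph{For every $r>0$, every periodic configuration of density one has $\phi_r$-energy per point at least $\sum_{x\in\Lambda\setminus\{0\}}\phi_r(x)$.}
\smallskip

\noindent By continuity, multiple points may be allowed. Let $P_\Lambda$ be the uniformly translated lattice, and let $P_\nu$ be as in \eqref{tile}. Periodize a cube made of $j^d$ independent copies of $\nu$, and let $j\to\infty$. The expected $\phi_r$-energy per point tends to $p_r(P_\nu)$, so $p_r(P_\nu)\ge p_r(P_\Lambda)$ for all $r$.

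By \eqref{vr} and \eqref{tile}, $L^{-d}U(\1_{K_L})\ge\W(P_\Lambda,1)\ge\xi$. Letting $L\to\infty$ in Corollary \ref{ueg}, we obtain
$$\xi=\W(P_\Lambda,1)=\int_0^\infty\Big(\sum_{x\in\Lambda}\phi_r(x)-\pi^{d/2}r^d-\beta(r)\Big)d\lambda(r).$$
For $s\ne0$ this is the classical Mellin representation of $\operatorname{sgn}(s)\zeta_\Lambda(s)$. For $s$ near $0$ the same representation reads
$$\zeta_\Lambda(s)+1=\frac2{\Gamma(s/2)}\int_0^\infty\Big(\sum_{x\in\Lambda}\phi_r(x)-\pi^{d/2}r^d-1+e^{-1/r^2}\Big)\frac{dr}{r^{1+s}}.$$
Differentiating at $s=0$ gives $\xi=\zeta_\Lambda'(0)$ in the logarithmic case.\qed

\subsection{Proof of item 3 of Theorem \ref{th1}}

We add to a uniform measure many narrow spikes, each carrying less than the charge of one point. A point placed on such a spike gains more than the local density would predict. Let $p=d/(d-s)$ and $q=2\cdot3^d$.

\step1{The measure}
Consider the probability density $\tau$ proportional to $\min(|x|^{s-d},T)\1_{B_1}$. As $T\to\infty$, $\int g\tau$ has order $\log T$, while $\|\tau\|_{L^p}$ has order $(\log T)^{1/p}$. So we can choose such densities $\tau_k$, and numbers $\ep_k>0$, with
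$$\sum_k\ep_k\le\frac1q,\qquad\sum_k\ep_k\|\tau_k\|_{L^p}<\infty,\qquad\ep_k\int g\tau_k\ge k.$$
Choose $\ell_k\to0$ with $1/\ell_k\in\mathbb N$ and $\ell_k^\alpha\int g\tau_k\le1$. Put $N_k=\ell_k^{-d}$ and $\tau_k'=N_k\tau_k(\cdot/\ell_k)$. Divide $K_1$ into $N_k$ cubes of side $\ell_k$, with uniform probability measures $\omega_{k,j}$. Take one point $x_{k,j}$ in each cube, to be specified below. Set
$$\mu^k=\frac{\ep_k}{N_k}\sum_j(\delta_{x_{k,j}}-\omega_{k,j})*\tau_k',\qquad\mu=3^{-d}\1_{K_3}+\sum_k\mu^k.$$

Each $\mu^k$ has zero mass, is supported in $\overline{K_3}$, and is at least $-\ep_k$. The spikes of one generation have bounded overlap. Therefore $\|\mu^k\|_{L^p}\le C\ep_k\|\tau_k\|_{L^p}$ and
$$\|g*\mu^k\|_{L^\infty}\le C\ep_k\Big(1+\ell_k^\alpha\int g\tau_k\Big)\le C\ep_k.$$
So $\mu$ is a probability density in $L^p$ with a bounded continuous potential. The function $V=-2g*\mu+\operatorname{dist}(\cdot,K_3)^2$ is continuous and admissible, with $\mu_V=\mu$ and $\zeta=0$ on $K_3$.

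\step2{The configurations}
Consider the signed measure
$$f_k=\sum_j(\delta_{x_{k,j}}-\omega_{k,j})*(\delta_0-q\ep_k\tau_k'),$$
and let $F_k$ be its energy without the self-interactions of the Dirac masses. If the $x_{k,j}$ are independent with laws $\omega_{k,j}$, the terms with different $j$ do not interact on average. We have $I\ge0$ and $q\ep_k\le1$. Also $I(\tau_k')\le\int g\tau_k'$, because $\tau_k'$ is radially decreasing. Hence
$$\E F_k\le N_k\Big(-2q\ep_k\int g\tau_k'+q^2\ep_k^2I(\tau_k')\Big)\le-qk\,N_k^{1+s/d}.$$
For each $k$, fix the points $x_{k,j}$ so that $F_k$ satisfies this bound.

Let $n=qN_k$. The measure $\sigma=n(\mu-\mu^k)-N_k\1_{K_1}$ is nonnegative and has mass $n-N_k$. Complete the points $x_{k,j}$ by $n-N_k$ independent points with law proportional to $\sigma$. The resulting configuration $\nu$ satisfies $\E(\nu-n\mu)=f_k$, and
$$\E F(\nu,n\mu)=F_k-\frac{I(\sigma)}{n-N_k}\le F_k.$$
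By \eqref{split}, $\Delta_n\le-q^{-s/d}k$ for $n=qN_k$. Hence $\liminf\Delta_n=-\infty$.\qed

\end{document}
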